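\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Generic regularity with critical drift]{Generic regularity of free boundaries in nonlocal obstacle problems with critical drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the obstacle problem $\min\{(-\Delta)^{1/2}u+b\cdot\nabla u,\,u-\varphi\}=0$ in $\R^n$, and prove that its free boundary generically consists of regular points only, in every dimension $n\ge2$ and for every drift $b$. More precisely, the obstacles with this property contain a set that is open and dense for the $C^{2,\alpha}$ norm, for all small $\alpha>0$. Near concave obstacles the perturbation can be taken small in $C^\infty$.

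The density and openness hold as well for every stable operator of order $1$ with drift whose kernel is measurable and comparable to that of $(-\Delta)^{1/2}$. The proof uses no monotonicity formula.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the free boundary $\de\{u>\varphi\}$ in the problem
\begin{equation}\label{eq.pb}
\min\big\{(-\Delta)^{1/2}u+b\cdot\nabla u,\ u-\varphi\big\}=0\quad\text{in }\R^n,\qquad \lim_{|x|\to\infty}u(x)=0,
\end{equation}
where $n\ge 2$ and $b\in\R^n$. It describes the optimal stopping of a Cauchy process with drift and, after harmonic extension, the thin obstacle problem with an oblique derivative. The drift has the same order as the diffusion, so it survives in every blow-up.

The free boundary is a $C^1$ hypersurface near its \emph{regular} points. The other points cannot be ruled out: already for $b=0$ and smooth $\varphi$ they may make up the whole free boundary \cite{FR21}. One therefore asks whether they disappear under small perturbations of the data, as Schaeffer \cite{Sch74} conjectured for the Laplacian. We show that they do, in all dimensions.

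\subsection{Known results}
The theory of regular points is due to Caffarelli, Salsa, and Silvestre \cite{CSS08} for the fractional Laplacian, to Caffarelli, Ros-Oton, and Serra \cite{CRS17} for general stable operators, and to Fern\'andez-Real and Ros-Oton \cite{FR18} in the presence of a critical drift. It is proved in \cite{FR18} that at each free boundary point $x_0$ of \eqref{eq.pb}
\begin{enumerate}[(i)]
\item either $u-\varphi$ behaves like $c\,((x-x_0)\cdot\nu)_+^{1+\gamma}$, with $c>0$ and $\gamma=\frac12+\frac1\pi\arctan(b\cdot\nu)$,
\item or $u-\varphi=O(|x-x_0|^{2-\eps})$ for every $\eps>0$.
\end{enumerate}
The points in (i) are the regular ones. Optimal regularity of $u$ was obtained later in \cite{FRS23}. The points in (ii) were left open in \cite{FR18}, for lack of a monotonicity formula.

For the classical obstacle problem, Schaeffer's conjecture was proved for $n=2$ by Monneau \cite{Mon03}, for $n\le4$ by Figalli, Ros-Oton, and Serra \cite{FRS20}, and for $n=5$ by Kim \cite{Kim26}. For the fractional Laplacian without drift, generic regularity was proved for $n=1$ in \cite{FR21} and for $n\le3$ in \cite{FT23,CC24}. These works treat almost every member of a monotone family of solutions, and they rely on monotonicity formulas. For general kernels, whether the points in (ii) generically form a small set is Open question~4.6 in \cite{FR24}.

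\subsection{Main result}
All norms below include the supremum norm, and $C^\infty$ stands for functions with bounded derivatives of all orders. We work in the class of obstacles
\[
\OO:=\Big\{\varphi\in C^{2,1}(\R^n):\ \limsup_{|x|\to\infty}\varphi(x)<0\Big\}.
\]
Any obstacle allowed in \cite{FR18} enters $\OO$ when an arbitrarily small constant is subtracted.

\begin{defi}\label{def.reg}
An obstacle $\varphi\in\OO$ is \emph{regular} if every point at which both terms of the minimum in \eqref{eq.pb} vanish is a regular free boundary point.
\end{defi}

For such an obstacle the whole free boundary is a compact $C^{1,\tau}$ hypersurface, for some $\tau>0$, and $u$ is a strict supersolution in the interior of the contact set.

\begin{thm}\label{thm.1}
Let $n\ge2$ and $b\in\R^n$. There is $\alpha_*>0$, depending only on $n$ and $|b|$, such that the following holds for every $\alpha\in(0,\alpha_*)$.
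\begin{enumerate}[\upshape(a)]
\item For every $\varphi\in\OO$ and $\eps>0$ there is a regular obstacle $\tilde\varphi\in\OO\cap C^\infty$ with $\|\tilde\varphi-\varphi\|_{C^{2,\alpha}(\R^n)}\le\eps$.
\item If $\varphi\in\OO$ is regular, so is every $\tilde\varphi\in\OO$ close enough to $\varphi$ in $C^{2,\alpha}(\R^n)$.
\end{enumerate}
\end{thm}

The topology is a real restriction of our method. We do not prove that regular obstacles are dense in $C^\infty$, nor that $\varphi-t$ is regular for almost every $t$, so Theorem~\ref{thm.1} does not contain the low dimensional results quoted above. We do obtain smooth perturbations for the obstacles considered in \cite[Section 9]{FR18}, which include those that are concave where positive.

\begin{thm}\label{thm.2}
Let $n\ge2$, $b\in\R^n$, and let $\varphi\in\OO\cap C^\infty$ satisfy $(\Delta+\de_{bb})\varphi\le0$ in $\{\varphi>0\}\neq\varnothing$. Then there is a finite dimensional space $\mathcal P\subset C^\infty_c(\R^n)$ such that $\varphi+\xi$ is regular for almost every $\xi$ in a neighbourhood of $0$ in $\mathcal P$.
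\end{thm}

The proof of Theorem~\ref{thm.1} does not classify the points in (ii). Writing $w=u-\varphi$, it goes as follows. First, we show that $\Delta w$ is bounded below by a quantity that tends to zero, at a H\"older rate, near the contact set. Second, we dig a fine array of small wells in the obstacle. They make $w$ subharmonic near the new free boundary, and they are placed so that this free boundary avoids them. Third, a continuity argument in the matrix $a$ upgrades $\Delta w\ge0$ to $a:D^2w\ge0$, locally, for every positive definite $a$. As a consequence the contact set is thin, at all small scales, around each non-regular point. Finally, thin sets have small capacity, so an affine perturbation of the obstacle is felt at all scales. This makes the parameters that produce a non-regular point a H\"older function of that point, and there are $n+1$ parameters.

Several ingredients have earlier sources. Improving a lower bound for second derivatives from one scale to the next goes back to Caffarelli \cite{Caf77}, and replaces monotonicity formulas in the work of Savin and Yu \cite{SY19}. Lemma~\ref{lem.pos}(a) is a variant of \cite[Lemma 6.2]{FR18}, which comes from \cite{CRS17}. Local semiconvexity estimates for smooth kernels were proved, by a different method, in \cite{RTW23}. The use of superharmonic obstacles to get nondegeneracy is from \cite{BFR18}, the wells recall the homogenisation of obstacle problems \cite{CM08}, and the final dimension count is in the spirit of \cite{Mon03,FRS20}.

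\subsection{General operators of order 1 with drift}
The argument needs neither an extension problem nor any smoothness of the kernel. Let
\begin{equation}\label{eq.L}
\LL v(x):=\int_{\R^n}\Big(v(x)-\frac{v(x+y)+v(x-y)}2\Big)K(y)\,dy+b\cdot\nabla v(x),
\end{equation}
where
\begin{equation}\label{eq.K}
K\text{ is even and homogeneous of degree }-n-1,\qquad 0<\lambda\le|y|^{n+1}K(y)\le\Lambda .
\end{equation}
This is the full class treated in \cite{FR18}. We define regular obstacles as before, for the problem
\begin{equation}\label{eq.pbL}
\min\{\LL u,\ u-\varphi\}=0\quad\text{in }\R^n,\qquad\lim_{|x|\to\infty}u(x)=0 .
\end{equation}

\begin{thm}\label{thm.3}
Let $n\ge2$, and let $\LL$ be of the form \eqref{eq.L}-\eqref{eq.K}. Then statements {\rm(a)} and {\rm(b)} of Theorem~\ref{thm.1} hold for \eqref{eq.pbL}, with $\alpha_*>0$ depending only on $n$, $\lambda$, $\Lambda$, and $|b|$.
\end{thm}

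When $b=0$ and $K$ is smooth away from the origin, the free boundaries given by (a) are $C^\infty$, by \cite{AR20}.

\subsection{Structure of the work}
Section~\ref{sec.2} collects preliminaries and proves that regular points are stable. Section~\ref{sec.3} contains growth and semiconvexity estimates. The four steps described above occupy Sections~\ref{sec.4} to \ref{sec.7}. Theorems~\ref{thm.1} and \ref{thm.3} are deduced in Section~\ref{sec.8}, and Theorem~\ref{thm.2} in Section~\ref{sec.9}.

\section{Notation and preliminaries}\label{sec.2}

From now on $\LL$ is of the form \eqref{eq.L}-\eqref{eq.K}. A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda,|b|$. We fix a smooth radial probability density $k$ supported in $B_1$, and write $k_r=r^{-n}k(\cdot/r)$ and $\jb x_r=(r^2+|x|^2)^{1/2}$. If a function $V\in C^{1,\tau}_{\rm loc}$ with $|V|\le C(1+|x|)^\beta$, $\beta<1$, has a global minimum at $x$, then
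\begin{equation}\label{eq.min}
\LL V(x)=-\int\big(V(x+y)-V(x)\big)K(y)\,dy .
\end{equation}
Also, for $\beta\in(0,1)$,
\begin{equation}\label{eq.weight}
\big|\LL\jb x_r^\beta\big|\le C_\beta\jb x_r^{\beta-1},\qquad\text{with }C_\beta\le C\beta\text{ if }\beta\le\tfrac12 .
\end{equation}
This follows from Taylor's formula for $|y|\le\jb x_r/2$, and from $|t^\beta-1|\le\beta|\log t|\max\{1,t^\beta\}$ for the remaining $y$.

Given $\varphi\in\OO$, let $u\ge0$ be the solution of \eqref{eq.pbL}, and set
\[
w=u-\varphi,\quad \mu=\LL u,\quad f=-\LL\varphi,\quad \Omega=\{w>0\},\quad\Gamma=\{w=0\}\cap\{\mu=0\}.
\]
Then $\LL w=f+\mu$, with $w,\mu\ge0$ and $w\mu=0$. The contact set $\{w=0\}$ is compact. By the maximum principle, $u$ is nondecreasing in $\varphi$ and $1$-Lipschitz with respect to it in the uniform norm. The rescaled function $w(x_0+rx)/(Hr^2)$ satisfies the same relations, with $f(x_0+rx)/(Hr)$ and $\mu(x_0+rx)/(Hr)$ in place of $f$ and $\mu$.

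\begin{thm}[{\cite[Lemma 3.1, Proposition 3.3, Theorem 1.3]{FR18}}]\label{thm.FR}
Let $\varphi\in\OO$. Then $D^2u\ge-\|\varphi\|_{C^{1,1}}\Id$, and $\|w\|_{C^{1,\tau}(\R^n)}\le C(\|\varphi\|_{C^{1,1}}+\|f\|_{C^1})$ with $\tau>0$ and $C$ universal. At each $x_0\in\de\Omega$, one of the following holds:
\begin{enumerate}[\upshape(i)]
\item $w(x)=c\,((x-x_0)\cdot\nu)_+^{1+\gamma}+o(|x-x_0|^{1+\gamma})$ for some $c>0$, $\gamma\in(0,1)$, $|\nu|=1$;
\item for each $\eps>0$ there is $C_\eps$ such that $\sup_{B_r(x_0)}w\le C_\eps r^{2-\eps}$ for all $r\in(0,1)$.
\end{enumerate}
Near points of type {\rm(i)}, called regular, $\de\Omega$ is a $C^{1,\tau}$ hypersurface.
\end{thm}

In particular $\mu$ is H\"older continuous, $\de\Omega\subset\Gamma$, and $\varphi$ is regular exactly when $\Gamma$ consists of regular points.

We handle derivatives of $w$ through differences $Dw=\int(w(\cdot+y)-w)\,d\pi(y)$, where $\pi$ is a finite positive measure with compact support. Since $Dw\ge0$ wherever $w=0$, and likewise for $\mu$,
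\begin{equation}\label{eq.diff}
Dw\ge0\ \text{ in }\R^n\setminus\Omega,\qquad \LL Dw\ge Df\ \text{ in }\{\mu=0\}\supset\Omega .
\end{equation}
One example is $D^e_hw=h^{-2}(w(\cdot+he)+w(\cdot-he)-2w)$, which is an average of $\de_{ee}w$. Another one, for a positive definite matrix $a$, is
\[
\Delta^a_hw:=c_kh^{-2}\int\big(w(\cdot+ha^{1/2}y)-w\big)k(y)\,dy .
\]
By the mean value formula, for the right constant $c_k$ this is the convolution of $a:D^2w$ with a probability density supported in a ball of radius $O(h)$. We write $\Delta_h$ when $a=\Id$.

\begin{lem}\label{lem.pos}
Given $\beta\in(0,1)$ and $R\ge2$, there is $C_\circ$ with the following property. Let $U$ be open, $\kappa>0$, and let $v\in C^{1,\tau}(\R^n)$ satisfy
\begin{equation}\label{eq.pos}
v\ge0\text{ in }\R^n\setminus U,\quad \LL v\ge-\kappa\text{ in }U,\quad v\ge-\kappa(1+|x|)^\beta\text{ in }\R^n,\quad \int_{B_R}v\ge C_\circ\kappa .
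\end{equation}
\begin{enumerate}[\upshape(a)]
\item Then $v\ge0$ in $B_1$, and $v>0$ at every point of $B_1$ where $\LL v\ge-\kappa$.
\item Let $|x_0|\le\frac12$, $|e|=1$, and $\theta,t_0\in(0,\frac18)$. If $B_{2\theta t}(x_0+te)\subset U$ for all $t\in(0,t_0]$, then $v(x_0+te)\ge c\kappa t^{1-\eps}$ for these $t$, with $c,\eps>0$ independent of $v$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi\ge0$ be smooth, zero in $B_1$, and equal to $(1+|x|)^\beta$ outside $B_2$. Put $V=v+\kappa\phi$. If $V$ has a nonpositive global minimum at some $x\in B_2$, then \eqref{eq.min} gives $\LL V(x)\le-c\int_{B_R}V\le-cC_\circ\kappa$. Hence $\LL v(x)<-\kappa$, if $C_\circ$ is large. Since $V\ge0$ outside $U\cap B_2$, we obtain $V\ge0$ in $\R^n$, and (a) follows.

For (b), fix $t\in(t_0/2,t_0]$, and let $t_j=2^{-j}t$ and $Q_j=B_{\theta t_j}(x_0+t_je)$. Let $\zeta_j$ be a standard cutoff, equal to $1$ in $Q_j$ and compactly supported in the concentric ball of twice the radius. These larger balls are disjoint and lie in $U\cap B_1$. Let $m_j\ge0$ be the largest number with $m_j\zeta_j\le V$. Then $V-m_j\zeta_j$ vanishes at some $x\in\supp\zeta_j$, and
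\[
I_j:=\int(V-m_j\zeta_j)(x+y)K(y)\,dy\le C\kappa+C_\theta\,m_j/t_j .
\]
Keeping only $x+y\in B_R$ gives $I_j\ge cC_\circ\kappa-Cm_j$. Keeping only the balls $Q_i$ with $i<j$ gives $I_j\ge c_\theta\sum_{i<j}m_i/t_i$. Therefore, for $C_\circ$ large,
\[
m_j/t_j\ge c\Big(\kappa+\sum_{i<j}m_i/t_i\Big),
\]
so that $m_j/t_j\ge c\kappa(1+c)^j$. Since $v\ge m_j$ in $Q_j$, this proves (b).
\end{proof}

This gives a way to recognise regular points.

\begin{lem}\label{lem.crit}
Let $w$ be a solution, possibly rescaled, let $x_0\in\de\Omega\cap B_{1/2}$ and $\eta\in(0,\frac12)$. Suppose that for each vector $e$ in a nonempty open set there are functions $v_{e,h}$ that satisfy \eqref{eq.pos} for all small $h>0$, with $U=\Omega$ and with $\kappa$ independent of $h$, and such that $\limsup_{h\downarrow0}v_{e,h}\le e\cdot\nabla w$ in $B_\eta(x_0)$. Then $x_0$ is regular.
\end{lem}

\begin{proof}
By Lemma~\ref{lem.pos}(a), $w$ is nondecreasing in $B_\eta(x_0)$ along an open cone of directions. As $x_0\in\de\Omega$, the set $\Omega$ contains this cone with vertex at $x_0$, near $x_0$. If $e$ is a unit vector in the cone, Lemma~\ref{lem.pos}(b) gives $\de_ew(x_0+te)\ge ct^{1-\eps}$ for small $t$. Thus $w(x_0+te)\ge ct^{2-\eps}$, which excludes case (ii) of Theorem~\ref{thm.FR}.
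\end{proof}

\begin{prop}\label{prop.stab}
Let $\alpha>0$, and let $\varphi_j,\varphi\in\OO$ with $\varphi_j\to\varphi$ in $C^{2,\alpha}(\R^n)$. Suppose that $x_j\in\Gamma_j$ and $x_j\to x_0$. Then $x_0\in\Gamma$. If $x_0$ is regular, then $x_j$ is a regular free boundary point of $w_j$ for all large $j$.
\end{prop}

\begin{proof}
The norms $\|f_j\|_{C^1}$ and $\|w_j\|_{C^{1,\tau}}$ are bounded, and $w_j\to w$ uniformly. By interpolation, $\nabla w_j\to\nabla w$ and $\mu_j\to\mu$ uniformly. Hence $x_0\in\Gamma$.

Let $x_0$ be regular, with $\gamma,\nu$ as in Theorem~\ref{thm.FR}, and set $W=r^{-1-\gamma}w(x_0+r\,\cdot)$. As $r\downarrow0$, the functions $W$ converge locally uniformly to $c(x\cdot\nu)_+^{1+\gamma}$. By semiconvexity, so do their gradients, and $|\nabla W|\le C(1+|x|)^\gamma$ in $\R^n$. Fix $\beta\in(\gamma,1)$. There is $c_1>0$ such that, given $\kappa>0$, for small $r$ we have
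\[
e\cdot\nabla W\ge-\tfrac\kappa4(1+|x|)^\beta,\qquad\int_{B_2}e\cdot\nabla W\ge 2c_1\qquad\text{whenever }|e-\nu|<\tfrac12 .
\]
The rescalings of $f_j$ have gradient $O(r^{1-\gamma})$. Take $\kappa=c_1/C_\circ$, fix $r$ small, and let $W_j=r^{-1-\gamma}w_j(x_0+r\,\cdot)$. For large $j$ and small $h$, the functions $v_{e,h}=(W_j(\cdot+he)-W_j)/h$ satisfy \eqref{eq.pos}, by \eqref{eq.diff}. At the point $(x_j-x_0)/r$ we have $\LL v_{e,h}\ge-\kappa$, so $v_{e,h}>0$ there for all small $h$. This shows that $x_j\in\de\Omega_j$, and Lemma~\ref{lem.crit} applies.
\end{proof}

\section{Growth and semiconvexity estimates}\label{sec.3}

In Sections~\ref{sec.3} to \ref{sec.6} the obstacle belongs to $\OO\cap C^\infty$, and $A\ge1$ is a constant such that
\[
w\le A,\qquad D^2w\ge-A\,\Id,\qquad|D^2f|\le A .
\]
One can take $A=1+C\|\varphi\|_{C^4}$. Note that $D^2w$ is a measure, whose mass on unit balls is uniformly bounded. Once a centre $x_0$ is chosen, we write
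\[
M(r):=r^{-2}\sup_{B_r(x_0)}w .
\]
The aim of this section is to show that a lower bound for $\Delta w$ controls both the growth of $w$ and the negative part of $D^2w$.

\begin{prop}\label{prop.growth}
There are universal exponents $\frac12<\beta_0<\beta_1<1$ such that the following holds.
\begin{enumerate}[\upshape(a)]
\item Let $r\in(0,1]$ and $E\ge A$. Suppose that $\mu$ vanishes at some point of $\overline{B_{r/8}(x_0)}$, and that $\Delta w\ge-E(r+|x-x_0|)^{\beta_1}$ in $\R^n$. Then, with $H=M(r)+Er^{\beta_1}$ and $C$ universal,
\[
M(R)\le CH(R/r)^{\beta_1}\ \text{ for }R\ge r,\qquad D^2w\ge-CH\big(1+|x-x_0|/r\big)^{\beta_1}\Id\ \text{ in }\R^n .
\]
\item Let $r_0\in(0,1]$ and $c_0>0$. Suppose that $\mu(x_0)=0$, that $\Delta w\ge0$ in $B_{r_0}(x_0)$, and that $M(r)\ge c_0r$ for $r\le r_0$. Then $M(r)\ge cr^{\beta_0}$ for $r\le r_0$, where $c>0$ depends only on $A$, $r_0$, $c_0$, and universal constants.
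\end{enumerate}
\end{prop}

We need two lemmas. The first turns lower bounds for averages into pointwise ones.

\begin{lem}\label{lem.avg}
Given $\beta\in(0,1)$, there are $\delta_\circ\in(0,\frac12)$ and $C$ with the following property. Let $U$ be open, $r\in(0,1]$, $E>0$, and $s(x)=\delta_\circ\min\{\jb x_r,1\}$. If $v\in C^{1,\tau}(\R^n)$ satisfies
\[
v\ge0\text{ in }\R^n\setminus U,\qquad\LL v\ge-E\text{ in }U,\qquad(v*k_{s(x)})(x)\ge-E\jb x_r^\beta\text{ for all }x,
\]
then $v\ge-CE\jb x_r^\beta$ in $\R^n$.
\end{lem}

\begin{proof}
Assume that $N:=\sup(-v/\jb x_r^\beta)>2E$. As $v$ is bounded, the supremum is attained at some $\bar x\in U$. Let $\varrho=\jb{\bar x}_r$, $s=s(\bar x)$, and $V=v+N\jb x_r^\beta\ge0$. Since $K\ge cs^{-1}k_s$, \eqref{eq.min} and \eqref{eq.weight} give
\[
cs^{-1}(N/2-E)\varrho^\beta\le\int V(\bar x+y)K(y)\,dy\le E+CN\varrho^{\beta-1}.
\]
We have $s\le\delta_\circ\varrho$ and $s\le\delta_\circ\varrho^\beta$. Hence $c(N/2-E)\le\delta_\circ E+C\delta_\circ N$, and $N\le CE$ if $\delta_\circ$ is small.
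\end{proof}

The second lemma studies the part of the equation that comes from long jumps. Let $K_r:=K\mathbf 1_{\{|y|>r/8\}}$.

\begin{lem}\label{lem.far}
Let $r,M>0$. Suppose that $w\le Mr^2$ in $B_r(x_0)$, and that $\mu(y)\le Mr$ for some $y\in\overline{B_{r/8}(x_0)}$. Let $F=f+K_r*w$. Then
\begin{equation}\label{eq.far1}
\operatorname*{ess\,inf}_{B_{r/2}(x_0)}\Delta F\le CM/r .
\end{equation}
If moreover $\Delta w\ge-g$ in $\R^n$, with $g\ge0$, and $G:=A+\int g(x)(r+|x-x_0|)^{-n-1}dx$, then
\begin{gather}
\int w(x)\,(r+|x-x_0|)^{-n-3}\,dx\le C(M/r+G),\label{eq.far2}\\
\mu\le C(Mr+Gr^2)\quad\text{in }B_{r/4}(x_0).\label{eq.far3}
\end{gather}
The constant $C$ is universal.
\end{lem}

\begin{proof}
Only the bound $|D^2f|\le A$ is used, so by scaling we may take $x_0=0$ and $r=1$. Write $\mu=\LL'w-F$, where
\[
\LL'w(x)=\int_{B_{1/8}}\Big(w(x)-\frac{w(x+z)+w(x-z)}2\Big)K(z)\,dz+b\cdot\nabla w(x)+w(x)\int K_1 .
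\]
Since $\mu\ge0$, we have
\begin{equation}\label{eq.Fup}
F*k_{1/16}\le\LL'(w*k_{1/16})\le CM\quad\text{in }B_{1/2}.
\end{equation}

Next we maximise $w(x)-65M|x-y|^2$ over $\overline{B_1}$. If the maximum is positive, it is attained at a point $y'\in\Omega$ with $|y'-y|<\frac18$. Otherwise it is zero, and we take $y'=y$. In both cases $y'\in B_{1/4}$, $\mu(y')\le\mu(y)$, and a paraboloid of size $CM$ touches $w$ from above at $y'$. Hence $\LL'w(y')\ge-CM$, and
\begin{equation}\label{eq.Flow}
F(y')\ge-CM .
\end{equation}
By the mean value formula, $F*k_{1/16}(y')-F(y')$ is a fixed multiple of an average of $\Delta F$ over $B_{1/16}(y')$. So \eqref{eq.Fup} and \eqref{eq.Flow} give \eqref{eq.far1}.

Now let $\sigma=\Delta w+g\ge0$ and $I=\int(1+|x|)^{-n-1}d\sigma$. Testing with a cutoff gives $\sigma(B_{3/4})\le C(M+G)$. For $x\in B_{1/2}$, the kernel $K_1(x-z)$ is at most $C(1+|z|)^{-n-1}$, and it is at least $c(1+|z|)^{-n-1}$ if $|z|\ge\frac34$. Since $\Delta F=\Delta f+K_1*(\sigma-g)$,
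\[
cI-C(M+G)\le\Delta F\le C(I+G)\quad\text{in }B_{1/2}.
\]
With \eqref{eq.far1}, this gives $I\le C(M+G)$, and then $|\Delta F|\le C(M+G)$ in $B_{1/2}$.

By \eqref{eq.Fup} it follows that $F\le C(M+G)$ in $B_{7/16}$. The classical Harnack inequality and \eqref{eq.Flow} yield $F\ge-C(M+G)$ in $B_{1/4}$. On the contact set $\LL'w\le0$, so $\mu\le-F$ there. This proves \eqref{eq.far3}.

Finally, let $\omega=(\frac1n+|x|^2)^{-\frac{n+1}2}$. Then $\Delta\omega=(n+1)(3|x|^2-1)(\frac1n+|x|^2)^{-\frac{n+5}2}$, which is at least $c|x|^{-n-3}$ outside $B_1$. As $\int w\,\Delta\omega=\int\omega\,\Delta w\le CI$ and $w\le M$ in $B_1$, we obtain \eqref{eq.far2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.growth}]
Take $x_0=0$, suppose that $\Delta w\ge-g$, and set
\[
J(R)=\int\frac{w(x)\,dx}{(R+|x|)^{n+3}},\qquad G(R)=A+\int\frac{g(x)\,dx}{(R+|x|)^{n+1}}+\frac1R\sup_{B_{2R}}g .
\]
Whenever $\mu$ vanishes somewhere in $\overline{B_{R/8}}$, \eqref{eq.far2} gives
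\begin{equation}\label{eq.J1}
J(R)\le C\big(M(R)/R+G(R)\big).
\end{equation}
On the other hand, $\sup_{B_R}w\le C\fint_{B_{2R}}w+CR^2\sup_{B_{2R}}g$ by the mean value inequality. Therefore
\begin{equation}\label{eq.J2}
M(R)/R\le C\big(J(R)-J(2R)\big)+CR^{-1}\sup_{B_{2R}}g .
\end{equation}
Combining the two, there is a universal $\theta<1$ such that
\begin{equation}\label{eq.J3}
J(2R)\le\theta J(R)+CG(R).
\end{equation}
We fix $\frac12<\beta_0<\beta_1<1$ with $\theta<2^{\beta_0-1}$.

(a) Here $G(R)\le CER^{\beta_1-1}$ for $r\le R\le1$, and $J(r)\le CH/r$. Iterating \eqref{eq.J3}, we get $J(R)\le C(R/r)^{\beta_1-1}H/r$ in this range. By \eqref{eq.J2}, the bound for $M(R)$ follows for $R\le1$. For $R\ge1$ it follows from $M(R)\le A\le E$.

To bound $D^2w$ we apply Lemma~\ref{lem.avg} to $v=D^e_hw$, with $|e|=1$, $h\le\delta_\circ r$, and the constant $CHr^{-\beta_1}\ge A$ in place of $E$. The first two hypotheses hold by \eqref{eq.diff}. For the third, if $\jb x_r\le1$ we move the differences onto $k_{s(x)}$ and use the bound for $M(2\jb x_r)$. If $\jb x_r>1$ we use $v\ge-A$. It remains to let $h\downarrow0$.

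(b) Take $g=nA\mathbf 1_{\R^n\setminus B_{r_0}}$, so that $G(R)\le CA/r_0$ for $R\le r_0/2$. Adding \eqref{eq.J2} over dyadic scales gives $J(r)\ge cc_0\log(r_0/r)$ for $r\le r_0/4$. So, below a radius that depends only on the stated quantities, \eqref{eq.J3} becomes $J(2R)\le2^{\beta_0-1}J(R)$. Hence $J(r)\ge cr^{\beta_0-1}$. Then \eqref{eq.J1} gives the result for small $r$, and for the remaining $r$ it follows from $M(r)\ge c_0r$.
\end{proof}

\section{Almost subharmonicity of solutions}\label{sec.4}

We now prove that the negative part of $\Delta w$ decays near any point where $w$ is small. No assumption is made on the type of point.

\begin{prop}\label{prop.sub}
There are universal constants $\alpha_0\in(0,\frac12]$ and $C$ such that, if $\eps\in(0,1]$ and $w(x_0)\le A\eps^3$, then
\[
\Delta w\ge-CA\,(\eps+|x-x_0|)^{\alpha_0}\quad\text{in }\R^n .
\]
\end{prop}

\begin{proof}
We may take $A=1$ and $x_0=0$. Given $\alpha\in(0,\frac12]$, let $N$ be the least constant such that $\sigma:=\Delta w+N\jb x_\eps^\alpha\ge0$. If the statement is false, there is a sequence of operators, solutions, and parameters along which $\alpha\to0$ and $N\to\infty$. We omit the index.

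{\it Step 1: The measure $\sigma$ is small at some scale.} Let $N_h=\max(-\Delta_hw/\jb x_\eps^\alpha)$, which tends to $N$ as $h\downarrow0$. By \eqref{eq.diff}, the maximum is attained at a point $x_h\in\Omega$. Since $\Delta_hw\ge-n$, we have $\jb{x_h}_\eps^\alpha\le n/N_h$. By \eqref{eq.min} and \eqref{eq.weight}, the nonnegative function $V_h=\Delta_hw+N_h\jb x_\eps^\alpha$ satisfies
\[
\int V_h(x_h+y)K(y)\,dy\le C+C\alpha N_h\jb{x_h}_\eps^{\alpha-1}.
\]
Let $\bar x$ be a limit point of $x_h$, and let $r=8\jb{\bar x}_\eps$. Then $\mu(\bar x)=0$, and $\eps\le r\le1$ once $N$ is large. As $K\ge cr^{-n-1}$ in $B_{4r}$, letting $h\downarrow0$ we find
\begin{equation}\label{eq.small}
\sigma(B_{2r})\le CNr^{n+\alpha}(\alpha+1/N).
\end{equation}

{\it Step 2: Contradiction.} Proposition~\ref{prop.growth}(a) applies with $E=Nr^{\alpha-\beta_1}$, that is, with $H=M(r)+Nr^\alpha$. So the functions $W=w(r\,\cdot)/(Hr^2)$ are bounded and uniformly semiconvex on compact sets. A subsequence converges locally uniformly to some $W_\infty\ge0$, and we may assume that $Nr^\alpha/H\to\vartheta\in[0,1]$. Then $\sup_{B_1}W_\infty=1-\vartheta$, and $W_\infty(0)=0$ because $W(0)\le1/N$.

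Since $|x|\le\jb{rx}_\eps/r\le1+|x|$ and $\alpha\to0$, it follows from \eqref{eq.small} that $\Delta W_\infty=-\vartheta$ in $B_2$. By the strong maximum principle, $W_\infty\equiv0$ in $B_2$. This forces both $\vartheta=0$ and $\vartheta=1$.
\end{proof}

\section{Density of nondegenerate obstacles}\label{sec.5}

\begin{defi}\label{def.nd}
An obstacle $\varphi\in\OO\cap C^\infty$ is \emph{nondegenerate} if there are $r_0\in(0,1]$ and $c_0,\eps_0>0$ such that, for every $\xi\in C^\infty$ with $\|\xi\|_{C^4}\le\eps_0$, we have $\varphi+\xi\in\OO$ and the corresponding solution satisfies
\begin{equation}\label{eq.N}
\Delta w\ge0\ \text{ in }B_{r_0}(x_0),\qquad\sup_{B_r(x_0)}w\ge c_0r^3\ \text{ for }r\le r_0,\qquad\text{for all }x_0\in\Gamma .
\end{equation}
\end{defi}

Note that \eqref{eq.N} implies $\Gamma=\de\Omega$. The result of this section is the following, and it is the only place where the $C^{2,\alpha}$ topology is needed for density.

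\begin{prop}\label{prop.dense}
Let $0<\alpha<2\alpha_0/3$. Every $\varphi\in\OO\cap C^\infty$ is a limit in $C^{2,\alpha}(\R^n)$ of nondegenerate obstacles.
\end{prop}

The perturbation will have constant negative Laplacian outside a family of small balls. We must be free to move these balls, and the next lemma shows that this creates no long range effects. Let $\Phi$ be the fundamental solution with $\Delta\Phi=\delta_0$.

\begin{lem}\label{lem.wells}
Given points $y_i\in B_5(20i)$, $i\in\Z^n$, there are weights $m_i\in[1,C]$ and a smooth function $\Psi$ such that
\[
\Delta\Psi=-1+\sum_im_i\,k(\cdot-y_i),\qquad\|\Psi\|_{C^j(\R^n)}\le C_j\ \text{ for all }j,
\]
where the constants depend only on $n$, $j$, and the fixed function $k$.
\end{lem}

\begin{proof}
Take $\chi\in C_c^\infty$, $\chi\ge0$, with $\sum_{l\in\Z^n}\chi(\cdot-l)=1$, and let $\chi_l=\chi(\cdot/N-l)$ with $N$ large. We look for polynomials $P_l$ of degree at most $2$ such that
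\[
\sum_im_{l,i}\,Q(y_i)=\int\chi_lQ\quad\text{whenever }\deg Q\le2,\qquad m_{l,i}:=20^n\chi_l(y_i)\big(1+P_l(y_i)\big).
\]
In the variable $x/N-l$ the sums are Riemann sums with mesh $O(1/N)$. Thus the matrix of this linear system is within $O(1/N)$ of the Gram matrix of the weight $\chi$, and its right-hand side is $O(1/N)$. For a fixed large $N$ there is a solution, with $|P_l|\le\frac12$ on $\supp\chi_l$. Then $m_i:=\sum_lm_{l,i}$ lies between $20^n/2$ and $2\cdot20^n$.

As $k$ is radial, $h_l:=\sum_im_{l,i}k(\cdot-y_i)-\chi_l$ is orthogonal to the harmonic polynomials of degree at most $2$. Expanding $\Phi$ in a Taylor series, we find $|D^j(\Phi*h_l)(x)|\le C_j(1+|x-Nl|)^{-n-1}$. We take $\Psi=\sum_l\Phi*h_l$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.dense}]
Fix $\alpha_1\in(\alpha,2\alpha_0/3)$. Let $\rho>0$ be small, depending on $\varphi$, and put
\[
q=\rho^{\alpha_1},\qquad R=\rho^{2/3},\qquad\text{so that }AR^{\alpha_0}/q\to0\text{ as }\rho\downarrow0 .
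\]
Three universal constants $\eta\in(0,\frac1{32})$, $P\ge1$, and $\delta\in(0,\eta/4)$ will be fixed in this order.

{\it Step 1: The perturbation.} Let $x_i=20\rho i$ for $i\in\Z^n$. We assign to each $i$ a type, a point $y_i\in B_{5\rho}(x_i)$, and a radius $s_i$. If $\mu\ge Pq\rho$ in $B_{3\rho}(x_i)$, then $i$ is of \emph{type I}, and we take $y_i=x_i$ and $s_i=\rho$. Otherwise we take $s_i=\delta\rho$, pick $z_i\in B_{3\rho}(x_i)$ with $\mu(z_i)<Pq\rho$, and distinguish two cases.
\begin{itemize}
\item \emph{Type II}: some ball of radius $\eta\rho$ lies in $\Omega\cap B_{2\rho}(z_i)$. We let $y_i$ be its centre.
\item \emph{Type III}: there is no such ball. We let $y_i=z_i$.
\end{itemize}

Let $\Psi$ and $m_i$ be given by Lemma~\ref{lem.wells} for the points $y_i/\rho$, and let $\zeta=\Phi*(k_\delta-k)$. This smooth function is nonpositive and supported in $\overline{B_1}$. Outside $B_{\eta/2}$ it is bounded independently of $\delta$, while $\zeta\le-D(\delta)$ in $B_{2\delta}$, with $D(\delta)\to\infty$ as $\delta\downarrow0$. Define
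\[
\psi(x)=q\rho^2\Big(\Psi(x/\rho)-\sup\Psi-1+\sum_{i\text{ of type II, III}}m_i\,\zeta\big((x-y_i)/\rho\big)\Big).
\]
Then $\psi\le-q\rho^2$, $\|\psi\|_{C^{2,\alpha}}\le C_\delta\,\rho^{\alpha_1-\alpha}$, and
\[
\Delta\psi=-q+g,\qquad g:=q\rho^n\sum_im_i\,k_{s_i}(\cdot-y_i)\ge0 .
\]
It suffices to show that $\varphi+\psi$ is nondegenerate when $\rho$ is small.

Let $\|\xi\|_{C^4}\le q\rho^2$, and mark with a tilde the objects associated with $\tilde\varphi=\varphi+\psi+\xi$. Put $p=-\psi-\xi\ge0$ and $Z=u-\tilde u$. Then
\[
Z\ge0,\qquad Z=w-\tilde w+p,\qquad\LL Z=\mu-\tilde\mu .
\]

{\it Step 2: If $i$ is of type III, then}
\begin{equation}\label{eq.III}
w\le q\rho^2\quad\text{and}\quad\mu\le CPq\rho\qquad\text{in }B_{\rho/32}(y_i).
\end{equation}
Every point of $B_\rho(y_i)$ is within distance $\eta\rho$ of the contact set. By Proposition~\ref{prop.sub},
\begin{equation}\label{eq.IIIsub}
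\Delta w\ge-CA(\rho+|x-y_i|)^{\alpha_0},\qquad\text{and }CA\rho^{\alpha_0}\le q .
\end{equation}
Suppose that $\Omega$ meets $B_{\rho/8}(y_i)$. We apply Proposition~\ref{prop.growth}(a) with centre $y_i$, $r=\rho$, and $E=CA\rho^{\alpha_0-\beta_1}$. Its two conclusions give $|\nabla w|\le C(M(\rho)+q)\rho$ in $B_{2\rho}(y_i)$. Hence $M(\rho)\le C\eta(M(\rho)+q)$, and we fix $\eta$ so that this implies $M(\rho)\le q$.

Thus $w\le q\rho^2$ in $B_{\rho/8}(y_i)$, whether or not $\Omega$ meets this ball. The bound for $\mu$ now follows from \eqref{eq.far3} with $r=\rho/8$, since $\mu(y_i)<Pq\rho$ and $G\le Cq/\rho$ by \eqref{eq.IIIsub}.

{\it Step 3: If $i$ is of type I, then $\tilde\mu>0$ in $B_{2\rho}(x_i)$.} In $B_{3\rho}(x_i)$ we have $w=0$, and none of the terms containing $\zeta$ is present. So in this ball
\[
0\le\tilde w=p-Z\le Cq\rho^2,\qquad|\nabla p|\le Cq\rho,\qquad|D^2p|\le Cq,
\]
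with $C$ independent of $P$ and $\delta$.

Suppose that $\tilde\mu(y)=0$ for some $y\in B_{2\rho}(x_i)$. Maximising $\tilde w(x)-C'q|x-y|^2$ over $\overline{B_\rho(y)}$, as in the proof of Lemma~\ref{lem.far}, we find $y'\in B_{\rho/2}(y)$ with $\tilde\mu(y')=0$ at which this paraboloid touches $\tilde w$ from above. Then $Z=p-\tilde w$ is touched from below at $y'$, in $B_{\rho/2}(y')$, by a function with gradient $O(q\rho)$ and Hessian $O(q)$. Also $Z(y')\le Cq\rho^2$, and $Z\ge0$ in $\R^n$. Therefore $\LL Z(y')\le Cq\rho$. But $\LL Z(y')=\mu(y')\ge Pq\rho$, a contradiction if we fix $P$ large.

{\it Step 4: If $i$ is of type II or III, then $\tilde w>0$ in $B_{2\delta\rho}(y_i)$.} We claim that
\begin{equation}\label{eq.drop}
Z\le C_1q\rho^2\quad\text{in }\R^n,\qquad\text{with }C_1\text{ independent of }\delta .
\end{equation}
Since $Z$ vanishes at infinity, we may assume that it has a positive maximum $m$ at a point $\bar x$. There $\mu(\bar x)\ge\LL Z(\bar x)>0$, so $w(\bar x)=0$ and $m\le p(\bar x)$. Outside the balls $B_{\eta\rho/2}(y_i)$ of type II or III we have $p\le Cq\rho^2$. As $w(\bar x)=0$, the only case left is $\bar x\in B_{\eta\rho/2}(y_i)$ with $i$ of type III.

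By \eqref{eq.III}, we then have $Z\le w+p\le Cq\rho^2$ in $B_{\eta\rho}(y_i)\setminus B_{\eta\rho/2}(y_i)$. Applying \eqref{eq.min} to $-Z$,
\[
c\,(m-Cq\rho^2)/\rho\le\LL Z(\bar x)\le\mu(\bar x)\le CPq\rho .
\]
This proves \eqref{eq.drop}. It follows that $\tilde w\ge p-Z\ge(D(\delta)-C_1)q\rho^2$ in $B_{2\delta\rho}(y_i)$, which is positive once we fix $\delta$ small.

By Steps 3 and 4,
\begin{equation}\label{eq.avoid}
\operatorname{dist}(\tilde\Gamma,\supp g)\ge\delta\rho .
\end{equation}

{\it Step 5: Subharmonicity.} Let $x_0\in\tilde\Gamma$, and translate so that $x_0=0$. Consider
\[
v:=\Delta\tilde w+g=\Delta(w-Z-\xi)+q,\qquad v_h:=\Delta_h(\tilde w+\psi)+q .
\]
Thus $v_h$ is an average of $v$. Since $\Delta_h\psi+q$ is an average of $g$, we have $v_h\ge0$ outside $\tilde\Omega$. Since $\LL(\tilde w+\psi)=\tilde\mu+f-\LL\xi$, we have $\LL v_h\ge-CA$ in $\tilde\Omega$.

By \eqref{eq.drop}, $w(0)\le C_1q\rho^2\le AR^3$, so Proposition~\ref{prop.sub} gives $\Delta w\ge-CA\jb x_R^{\alpha_0}$. Let $\delta_\circ$ be the constant of Lemma~\ref{lem.avg} for $\beta=\beta_1$. If $\delta_\circ R/4\le s\le\jb x_R$, then $|Z*\Delta k_s|\le Cq\rho^2/R^2=o(q)$. Hence, for small $\rho$,
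\begin{equation}\label{eq.vavg}
(v*k_s)(x)\ge q/2-CA\jb x_R^{\alpha_0},
\end{equation}
and the same holds for $v_h$ when $h\le R$. Lemma~\ref{lem.avg}, with $r=R$ and $E=CAR^{\alpha_0-\beta_1}$, yields
\[
v_h\ge-\kappa(1+|x|/R)^{\beta_1},\qquad\kappa:=CAR^{\alpha_0}=o(q).
\]
Together with \eqref{eq.vavg} at $x=0$ and $s=R$, this gives $\fint_{B_{2R}}v_h\ge cq$. So Lemma~\ref{lem.pos} applies to $v_h(R\,\cdot)$. Letting $h\downarrow0$, we obtain
\begin{equation}\label{eq.vpos}
v\ge0\ \text{ in }B_R,\qquad v\ge-\kappa(1+|x|/R)^{\beta_1}\ \text{ in }\R^n .
\end{equation}
By \eqref{eq.avoid}, $\Delta\tilde w=v\ge0$ in $B_{\delta\rho}$.

{\it Step 6: Lower bound for the growth.} Let $r\le\delta\rho/2$ and $F=\tilde f+K_r*\tilde w$. In $B_{r/2}$ we have $\LL g=-K_r*g$, by \eqref{eq.avoid}. Since $\tilde f=f-\LL\psi-\LL\xi$, the terms with $g$ cancel, and
\[
\Delta F=\Delta f-\Delta\LL\xi+K_r*v\qquad\text{in }B_{r/2}.
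\]
By \eqref{eq.vavg} and \eqref{eq.vpos}, $v$ has mass at least $cqR^n$ in $B_{R/4}(Re_1/2)$. Using \eqref{eq.vpos} for the rest of the integral,
\[
\Delta F\ge(cq-C\kappa)/R-CA\ge1\qquad\text{in }B_{r/2},
\]
if $\rho$ is small. As $\tilde\mu(0)=0$, \eqref{eq.far1} gives $\sup_{B_r}\tilde w\ge cr^3$. We have proved \eqref{eq.N}, with $r_0=\delta\rho/2$ and $c_0$ independent of $\xi$.
\end{proof}

\section{The contact set around non-regular points}\label{sec.6}

Throughout this section $w$ satisfies \eqref{eq.N}. Smallness of a radius, and the notation $o(1)$, are uniform among all such solutions with given $\LL$, $A$, $r_0$, and $c_0$. We prove the following.

\begin{prop}\label{prop.thin}
For every $\delta>0$ there is $r_\delta>0$, uniform in the above sense, such that if $x_0\in\Gamma$ is not regular and $r\le r_\delta$, then $\{w=0\}\cap B_r(x_0)$ lies within distance $\delta r$ of a hyperplane.
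\end{prop}

For $x_0\in\Gamma$ let $w_r=w(x_0+r\,\cdot)/(r^2M(r))$, and let $f_r$ be the corresponding right-hand side. Proposition~\ref{prop.growth}(b) gives $r^{\beta_1}=o(M(r))$. So part (a) of that proposition, with $E=nAr_0^{-\beta_1}$, shows that for small $r$
\begin{equation}\label{eq.wr}
\begin{gathered}
w_r(0)=0,\qquad\sup_{B_1}w_r=1,\qquad0\le w_r\le C(1+|x|)^{2+\beta_1},\\
D^2w_r\ge-C(1+|x|)^{\beta_1}\Id,\qquad|D^2f_r|\le o(1).
\end{gathered}
\end{equation}
In particular the family $w_r$ is locally uniformly Lipschitz. Fix $\beta_2=(1+\beta_1)/2$.

\begin{lem}\label{lem.conv}
For every positive definite matrix $\bar a$ there is a uniform radius $r(\bar a)>0$ such that $\bar a:D^2w\ge0$ in $B_{r(\bar a)}(x_0)$, for all $x_0\in\Gamma$.
\end{lem}

\begin{proof}
Let $S$ be the segment of matrices joining $\Id$ to $\bar a$. The statement holds for $\Id$. It is enough to find $\vartheta>0$ such that, if it holds for $a\in S$, then it holds for every $a'\in S$ with $|a'-a|\le\vartheta$. Constants in this proof may depend on $S$, but not on $\vartheta$.

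Assume the statement for $a$. By \eqref{eq.wr}, the measure $\sigma=a:D^2w_r$ is nonnegative in $B_{r(a)/r}$ and is at least $-C(1+|x|)^{\beta_1}$ elsewhere. Hence $\sigma\ge-o(1)(1+|x|)^{\beta_2}$.

Moreover $\sigma(B_{3/2})\ge c_1>0$, for some $c_1$ that depends only on $S$ and the constants $C$ in \eqref{eq.wr}. Otherwise, by compactness, we would find a nonnegative solution of a constant coefficient elliptic equation in $B_{3/2}$ that vanishes at the origin and has supremum $1$ in $B_1$.

Write $a'=(1-C\vartheta)a+B$, with $0\le B\le C'\vartheta\,\Id$. Using \eqref{eq.wr} to bound $B:D^2w_r$ from below, we get for small $r$ and $h$
\[
\Delta^{a'}_hw_r\ge-C\vartheta(1+|x|)^{\beta_2},\qquad\int_{B_2}\Delta^{a'}_hw_r\ge c_1/2-C\vartheta .
\]
By \eqref{eq.diff} and \eqref{eq.wr}, $\LL\Delta_h^{a'}w_r\ge-o(1)$ in $\{w_r>0\}$. If $\vartheta$ is small, Lemma~\ref{lem.pos} applies with $\kappa=C\vartheta$. Letting $h\downarrow0$, we find $a':D^2w_r\ge0$ in $B_1$.
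\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.thin}]
If the statement fails for some $\delta$, there are solutions, non-regular points, and radii $r_j\downarrow0$ for which the rescalings $W_j$, defined as above, have the following property: $\{W_j=0\}\cap B_1$ is not within distance $\delta$ of any hyperplane. Passing to a subsequence, $W_j\to W$ locally uniformly, and $W\not\equiv0$. By Lemma~\ref{lem.conv}, $W$ is convex. The convex set $\{W=0\}\cap\overline{B_1}$ contains the origin and lies in no hyperplane, so it contains a ball $B_\eta(y_0)$.

{\it Step 1: The $W_j$ are almost convex.} We claim that
\begin{equation}\label{eq.almost}
D^2W_j\ge-o(1)(1+|x|)^{\beta_2}\Id .
\end{equation}
Fix $\kappa>0$. We apply Lemma~\ref{lem.avg} to $D_h^ew$ in the original variables, with $\beta=\beta_2$, $r=r_j$, and $E=\kappa M(r_j)r_j^{-\beta_2}$. For large $j$ we have $E\ge A$. Outside a fixed large ball of the rescaled variables, the hypothesis on averages follows from \eqref{eq.wr}, since $\beta_2>\beta_1$. Inside that ball it holds for large $j$, because the radii of the averages are bounded below and $W_j$ converges to a convex function. This gives \eqref{eq.almost} with $C\kappa$ in place of $o(1)$, and $\kappa$ was arbitrary.

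{\it Step 2: Interior zeros of $W$.} Suppose that $W=0$ in a ball $B_s(y)$. We claim that the rescaled functions $\mu_j$ are positive in $\overline{B_{s/8}(y)}$ for large $j$. Otherwise we can use \eqref{eq.far2}, with $G\le CA/r_0$ in the original variables. After rescaling it reads
\[
\int W_j\,(s+|x-y|)^{-n-3}dx\le Cs^{-3}\sup_{B_s(y)}W_j+\frac{CAr_j}{r_0M(r_j)} .
\]
The right-hand side tends to zero, which contradicts $W\not\equiv0$.

Consequently $W_j=0$ in $B_{\eta/8}(y_0)$ for large $j$. Also, as $\mu_j(0)=0$, the origin is not an interior point of $\{W=0\}$.

{\it Step 3: The origin is regular for $W_j$.} For $y$ near $y_0$ consider
\[
b_y(x)=W(x+y)-W(x)-y\cdot\nabla W(x)\ge0 .
\]
If $b_{y_0}=0$ almost everywhere, then $W$ is affine along lines parallel to $y_0$. Being nonnegative, it is constant along them, and so it vanishes in $B_\eta$. This contradicts Step 2. Hence there are $R\ge2$, $c_1>0$, and $\eta'\in(0,\eta/16)$ such that $\int_{B_R}b_y\ge2c_1$ for all $y\in B_{\eta'}(y_0)$. For these $y$ define
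\[
v_{y,h}(x)=W_j(x+y)-W_j(x)+h^{-1}\big(W_j(x-hy)-W_j(x)\big).
\]
This is a difference as in \eqref{eq.diff}. It is also the integral of $\de_{yy}W_j$ against a positive measure of mass at most $1$ on the segment $[x-hy,x+y]$. By \eqref{eq.wr} and \eqref{eq.almost},
\[
v_{y,h}\ge-o(1)(1+|x|)^{\beta_2}\ \text{ in }\R^n,\qquad\LL v_{y,h}\ge-o(1)\ \text{ in }\{W_j>0\}.
\]
Since $\nabla W_j\to\nabla W$ in $L^1_{\rm loc}$, we have $\int_{B_R}v_{y,h}\ge c_1$ for large $j$ and small $h$. So \eqref{eq.pos} holds with $\kappa=c_1/C_\circ$.

Finally, if $|x|<\eta'$ then $W_j(x+y)=0$, and therefore $\lim_{h\downarrow0}v_{y,h}(x)\le-y\cdot\nabla W_j(x)$. By Lemma~\ref{lem.crit} the origin is a regular point of $W_j$, a contradiction.
\end{proof}

\section{Removal of non-regular points}\label{sec.7}

The purpose of this section is to prove that the thin points left by Proposition~\ref{prop.thin} are unstable.

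\begin{prop}\label{prop.remove}
Let $\varphi$ be nondegenerate. Then there is a finite dimensional space $\mathcal P\subset C_c^\infty(\R^n)$ such that $\varphi+\xi$ is regular for almost every $\xi$ in a neighbourhood of $0$ in $\mathcal P$.
\end{prop}

\subsection{The fundamental solution}
We call a function \emph{admissible} if it is uniformly H\"older continuous and $O((1+|x|)^{-n-1})$.

\begin{lem}\label{lem.G}
There is a function $\GG$, homogeneous of degree $1-n$, such that
\[
c|x|^{1-n}\le\GG(x)\le C|x|^{1-n},\qquad\|\GG\|_{C^{1,1/2}(B_2\setminus B_{1/2})}\le C,
\]
with universal constants. If $g$ is admissible, then $\GG*g\in C^{1,\tau}(\R^n)$ for some $\tau>0$, it vanishes at infinity, and $\LL(\GG*g)=g$.
\end{lem}

\begin{proof}
Let $p$ be the density at time $1$ of the symmetric stable process with L\'evy density $K$. By \cite[Theorem 1.1]{CK03}, $p$ is comparable to $(1+|x|)^{-n-1}$. Splitting the jumps at size $1$, we write $p=p^0*\Pi$, where $p^0\ge0$ is a Schwartz density and $\Pi$ is a probability measure. The upper bound for $p$ gives $\Pi(B_1(x))\le C(1+|x|)^{-n-1}$, and thus $|D^jp|\le C_j(1+|x|)^{-n-1}$.

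The heat kernel of $\LL$ is $p_t(x)=t^{-n}p(x/t-b)$. It is comparable to $t(t+|x|)^{-n-1}$, and $|D^jp_t|\le C_jt^{1-j}(t+|x|)^{-n-1}$. As $n\ge2$, the function $\GG=\int_0^\infty p_t\,dt$ has the stated bounds; for the last one, interpolate between $j=1$ and $j=2$.

If $g$ is admissible with H\"older exponent $\tau'<1$, then $|D^j(p_t*g)|\le C\min\{t^{\tau'-j},t^{-n-j}\}$ for $j=1,2$. So $\GG*g\in C^{1,\tau}$ for $\tau<\tau'$, and the equation follows by integrating $\LL(p_t*g)=-\de_t(p_t*g)$.
\end{proof}

By the maximum principle, $u=\GG*\mu$, and $\phi=\GG*\LL\phi$ for every compactly supported $\phi\in C^{1,1/2}$. The next lemma is a form of Kato's inequality.

\begin{lem}\label{lem.kato}
Let $\sigma$ and $g$ be admissible, and suppose that $V=\GG*(\sigma+g)$ satisfies $\sigma V\le0$. Then $\GG*|\sigma|\le\GG*|g|$.
\end{lem}

\begin{proof}
Let $Z_1=\GG*(g^--\sigma^+)$ and $Z_2=\GG*(g^+-\sigma^-)$. Then $Z_2-Z_1=V$ and $Z_1+Z_2=\GG*(|g|-|\sigma|)$, so it suffices to show that $\min\{Z_1,Z_2\}\ge0$.

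Suppose that this function has a negative minimum at $x$. If $\sigma(x)>0$, then $V(x)\le0$, so the minimum is attained by $Z_2$, and $\LL Z_2(x)=g^+(x)\ge0$. If $\sigma(x)<0$, the same holds for $Z_1$. If $\sigma(x)=0$, both $\LL Z_1(x)$ and $\LL Z_2(x)$ are nonnegative. In every case we contradict \eqref{eq.min}.
\end{proof}

\subsection{Separation of solutions}
Fix $\zeta\in C_c^\infty(B_3)$ with $\zeta=1$ in $B_2$, and let $\eps=\frac1{4(n+1)}$.

\begin{lem}\label{lem.sep}
There is a universal $\delta>0$ such that the following holds. Let $\varphi_1,\varphi_2\in\OO$ satisfy $\varphi_1-\varphi_2=\zeta(\cdot-z)\,\ell$, where $|z|\le1$ and $\ell$ is affine. Let $d\in(0,2^{-6}]$. Suppose that, for each $R\in[d,1/\delta]$, each of the sets $\{w_1=0\}\cap B_R$ and $\{w_2=0\}\cap B_R$ lies within distance $2\delta R$ of a hyperplane. Then
\[
\big(|\ell(0)|+|\nabla\ell|\big)\,d^{1+\eps}\le C\sup_{B_d}|w_1-w_2| .
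\]
\end{lem}

\begin{proof}
Let $\psi=\varphi_1-\varphi_2$, $\sigma=\mu_1-\mu_2$, and $v=w_1-w_2$. Then $v=\GG*\sigma-\psi$ and $\sigma v\le0$. Dividing these three functions by a constant, we assume that $|\ell(0)|+|\nabla\ell|=1$. Put
\[
m(R)=R^{1-n}\int_{B_R}|\sigma|,\qquad\omega=1/|\log\delta| .
\]
For $d\le R\le1/\delta$ we have
\begin{equation}\label{eq.cap}
m(R)\le C\omega\sup_{B_{2R}}\GG*\big(|\sigma|\mathbf 1_{B_R}\big).
\end{equation}
Indeed, half of the mass of $|\sigma|$ in $B_R$ lies within distance $2\delta R$ of a single hyperplane $\Sigma$. For $y$ in that part of $B_R$, the average of $\GG(\cdot-y)$ over $\Sigma\cap B_{2R}$ is at least $cR^{1-n}|\log\delta|$.

{\it Step 1: Large scales.} Lemma~\ref{lem.kato} gives $\GG*|\sigma|\le\GG*|\LL\psi|\le C(1+|x|)^{1-n}$. Evaluating at $|x|=R$, and using also \eqref{eq.cap}, we obtain
\begin{equation}\label{eq.large}
m(R)\le C\min\{\omega,(1+R)^{1-n}\}\quad\text{for }R\ge d,\qquad\text{so that}\quad\sum_{i\ge0}m(2^i)\le C\omega^{1/2}.
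\end{equation}

{\it Step 2: From one scale to the next.} For $j\in\Z$ let $\rho_j=2^{-j}$ and $\chi_j=\chi(\cdot/\rho_j)$, where $\chi\in C_c^\infty(B_1)$, $0\le\chi\le1$, and $\chi=1$ in $B_{1/2}$. For $j\ge0$ let
\[
F_j=\GG*\big((1-\chi_j)\sigma\big)-\psi,
\]
let $\ell_j$ be its first order Taylor polynomial at the origin, and set
\[
P_j=|\ell_j(0)|+\rho_j|\nabla\ell_j|,\qquad T_j=\sum_{i\le j}m(\rho_i)\,(\rho_j/\rho_i)^{3/2}.
\]
Recall that $\psi$ is affine in $B_1$. Splitting $\sigma$ over dyadic annuli and using Lemma~\ref{lem.G}, we get
\begin{equation}\label{eq.FP}
\rho_j^{3/2}[\nabla F_j]_{C^{1/2}(B_{\rho_j/4})}\le CT_j,\qquad P_{j+1}\ge\tfrac12P_j-Cm(\rho_j).
\end{equation}
In the same way, \eqref{eq.large} gives $T_0\le C\omega^{1/2}$ and $P_0\ge1-C\omega^{1/2}$.

We claim that
\begin{equation}\label{eq.key}
m(\rho_{j+6})\le C\omega\,(P_j+T_j)\qquad\text{if }j\ge0\text{ and }\rho_{j+6}\ge d .
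\end{equation}
The function $V=\GG*(\chi_j\sigma)+\chi_{j+2}F_j$ equals $v$ in $B_{\rho_j/8}$, which contains the support of $\chi_{j+3}\sigma$. We write it as
\[
V=\GG*(\chi_{j+3}\sigma+g),\qquad g=(\chi_j-\chi_{j+3})\sigma+\LL(\chi_{j+2}F_j).
\]
Then Lemma~\ref{lem.kato} gives $\GG*|\chi_{j+3}\sigma|\le\GG*|g|$. The first term of $g$ is supported in $B_{\rho_j}\setminus B_{\rho_j/16}$. By \eqref{eq.FP}, the second is bounded by $C(P_j+T_j)\rho_j^n(\rho_j+|x|)^{-n-1}$. As $m(\rho_j)\le T_j$, it follows that $\GG*|g|\le C(P_j+T_j)$ in $B_{\rho_j/32}$. Now \eqref{eq.key} follows from \eqref{eq.cap}.

{\it Step 3: Iteration.} Let $\vartheta>0$ be a small universal constant. We show that, if $\delta$ is small enough,
\begin{equation}\label{eq.ind}
m(\rho_j)\le\vartheta P_j\qquad\text{for all }j\ge0\text{ with }\rho_j\ge d .
\end{equation}
For $j\le5$ this follows from \eqref{eq.large} and \eqref{eq.FP}. We may also assume that $T_0\le\vartheta P_0$.

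Suppose that \eqref{eq.ind} holds up to some $j\ge5$. By \eqref{eq.FP}, and since $\vartheta$ is small, $P_{i+1}\ge2^{-1-\eps}P_i$ for $i\le j$. Because $1+\eps<\frac32$, summing a geometric series gives $T_i\le C\vartheta P_i$ for $0\le i\le j$. If $\rho_{j+1}\ge d$, then \eqref{eq.key} yields
\[
m(\rho_{j+1})\le C\omega P_{j-5}\le C\omega P_{j+1}\le\vartheta P_{j+1}.
\]
This proves \eqref{eq.ind}, along with the bounds $P_j\ge\frac12\rho_j^{1+\eps}$ and $T_j\le C\vartheta P_j$.

Choose $j$ with $\rho_{j+1}<d\le\rho_j$. Since $v=\ell_j+(F_j-\ell_j)+\GG*(\chi_j\sigma)$,
\[
\sup_{B_d}|v|\ge\fint_{B_{\rho_j/4}}|v|\ge cP_j-CT_j-Cm(\rho_j)\ge(c-C\vartheta)P_j\ge c'd^{1+\eps}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.remove}]
Let $\delta$ be given by Lemma~\ref{lem.sep}. Let $r_\delta\le1$ be the radius of Proposition~\ref{prop.thin}, which we can take to be the same for all the obstacles $\varphi+\xi$ in Definition~\ref{def.nd}, and put $s=\delta r_\delta/2$. Decreasing $\eps_0$, the contact sets of these obstacles lie in a fixed compact set. We cover it by closed balls $Q_i=\overline{B_s(z_i)}$, $1\le i\le m$, and let $\mathcal P$ consist of the functions
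\[
\xi=\sum_{i=1}^m\zeta\big((\cdot-z_i)/s\big)\,\ell_i,\qquad\ell_i\text{ affine}.
\]
We restrict the parameters $(\ell_1,\dots,\ell_m)$ to a small neighbourhood of zero, on which $\|\xi\|_{C^4}\le\eps_0$. Let $\mathcal B_i$ be the set of parameters for which $\Gamma\cap Q_i$ contains a non-regular point. It is relatively closed, by Proposition~\ref{prop.stab}. By Fubini's theorem, it is enough to show that, when the other parameters are fixed, the set of $\ell_i\in\R^{n+1}$ in $\mathcal B_i$ has measure zero.

Since $\Gamma=\de\Omega$, each non-regular point $x$ satisfies
\begin{equation}\label{eq.CN}
\sup_{B_r(x)}w\le Nr^{2-\eps}\qquad\text{for all }r\in(0,1),
\end{equation}
for some integer $N$, by Theorem~\ref{thm.FR}. Fix $N$. Suppose that two values $\ell,\ell'$ of $\ell_i$ give non-regular points $x,x'\in Q_i$ that satisfy \eqref{eq.CN}, and let $|x-x'|/s\le d\le2^{-6}$, $d>0$.

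We translate $x$ to the origin and dilate by $1/s$. For $R\in[d,1/\delta]$, the ball $B_{sR}(x)$ lies in $B_{2sR}(x')$, and $2sR\le r_\delta$. So Proposition~\ref{prop.thin} provides the hypothesis of Lemma~\ref{lem.sep}. By that lemma and \eqref{eq.CN}, $|\ell-\ell'|\,d^{1+\eps}\le C_{N,s}\,d^{2-\eps}$. Taking $d$ as small as allowed,
\[
|\ell-\ell'|\le C_{N,s}\,|x-x'|^{1-2\eps}\qquad\text{whenever }|x-x'|\le2^{-6}s .
\]
Thus the values of $\ell_i$ in question form the image of a subset of $\R^n$ under a locally H\"older map of exponent $1-2\eps$. This image has Hausdorff dimension at most $n/(1-2\eps)<n+1$, and so it has measure zero. We conclude by taking the union over $N$.
\end{proof}

\section{Proof of Theorems \ref{thm.1} and \ref{thm.3}}\label{sec.8}

\begin{proof}[Proof of Theorem~\ref{thm.3}]
Let $\alpha_*=2\alpha_0/3$, with $\alpha_0$ from Proposition~\ref{prop.sub}, and let $\alpha\in(0,\alpha_*)$.

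(a) By mollification, any $\varphi\in\OO$ is a limit in $C^{2,\alpha}$ of obstacles in $\OO\cap C^\infty$. By Proposition~\ref{prop.dense}, these are limits of nondegenerate obstacles. By Proposition~\ref{prop.remove}, each nondegenerate obstacle is a limit of smooth regular ones.

(b) Let $\varphi$ be regular, and suppose that obstacles $\varphi_j\in\OO$ that are not regular converge to $\varphi$ in $C^{2,\alpha}$. Choose non-regular points $x_j\in\Gamma_j$. Since $\varphi_j(x_j)=u_j(x_j)\ge0$ and $\limsup_{|x|\to\infty}\varphi<0$, a subsequence converges to a point $x_0$. By Proposition~\ref{prop.stab}, $x_0\in\Gamma$, so $x_0$ is regular, and then so is $x_j$ for large $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.1}]
Apply Theorem~\ref{thm.3} with $K(y)=c_n|y|^{-n-1}$.
\end{proof}

\section{Concave obstacles}\label{sec.9}

For the obstacles in Theorem~\ref{thm.2} no wells are needed, since they are already nondegenerate in suitable coordinates. We use the factorisation from \cite[Proposition 9.1]{FR18}.

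\begin{proof}[Proof of Theorem~\ref{thm.2}]
Let $K(y)=c_n|y|^{-n-1}$, $a=\Id+b\otimes b$, and $\LL^*=(-\Delta)^{1/2}-b\cdot\nabla$. Then $\LL^*\LL=-a:D^2$.

As $\{\varphi>0\}\ne\varnothing$, we have $\mu\not\equiv0$ and $u>0$, so the contact set is a compact subset of $\{\varphi>0\}$. Fix a neighbourhood $U\Subset\{\varphi>0\}$ of it. Let $\tilde\varphi=\varphi+\xi$, with $\|\xi\|_{C^4}$ small. Since $\tilde w$ and $\tilde\mu$ are uniformly close to $w$ and $\mu$, there are $r_0,c>0$, independent of $\xi$, such that $B_{r_0}(x_0)\subset U$ for all $x_0\in\tilde\Gamma$, and
\[
K*\tilde\mu\ge2c,\qquad a:D^2\tilde\varphi\le c\qquad\text{in }U .
\]
In $\tilde\Omega\cap U$ we have $a:D^2\tilde u=-\LL^*\tilde\mu=K*\tilde\mu$, and therefore
\begin{equation}\label{eq.strict}
a:D^2\tilde w\ge c\qquad\text{in }\tilde\Omega\cap U .
\end{equation}

In the interior of the contact set $\tilde\mu$ is smooth. If it vanished at a point there, the same computation would give $a:D^2\tilde\varphi=a:D^2\tilde u\ge2c$ at that point, which is false. Hence $\tilde\Gamma=\de\tilde\Omega$.

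Since $\tilde w\ge0$ is continuous and vanishes outside $\tilde\Omega$, \eqref{eq.strict} implies $a:D^2\tilde w\ge0$ in $U$. It also implies that $\sup_{B_r(x_0)}\tilde w\ge c'r^2$ for $x_0\in\tilde\Gamma$ and $r\le r_0$. To see this, apply the maximum principle to $\tilde w-c|x-y|^2/(2\operatorname{tr}a)$ in $\tilde\Omega\cap B_{r/2}(y)$, for $y\in\tilde\Omega$, and let $y\to x_0$.

The change of variables $x=a^{1/2}x'$ turns $a:D^2$ into the Laplacian. It preserves the class \eqref{eq.L}-\eqref{eq.K}, with other constants, and it preserves regular points. In the new variables $\varphi$ is nondegenerate, and the theorem follows from Proposition~\ref{prop.remove}.
\end{proof}

\end{document}
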